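\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmk}{Remark}
\newtheorem*{ex}{Example}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tM}{\widetilde M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\bE}{\mathbf E}
\newcommand{\bA}{\mathbf A}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Uniqueness and non-positive curvature]{Uniqueness of the harmonic map flow characterizes non-positive curvature}
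\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed targets for which Struwe's uniqueness question for the harmonic map flow on $\R^n$ has an affirmative answer. For every $n\geq3$, they are exactly the manifolds of non-positive sectional curvature. A single tangent plane of positive curvature produces a $0$-homogeneous map, smooth away from the origin, from which two different self-expanding flows start. Both satisfy the parabolic stationary condition and the monotonicity formula. If such a target has conjugate points, or has no focal points, or is a surface, we also obtain two flows on a flat torus that share their initial map and are smooth at positive times.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected Riemannian manifold, isometrically embedded in $\R^N$ with second fundamental form $A$. The gradient flow of the Dirichlet energy for maps $\R^n\to M$ is
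\begin{equation}\label{eq:flow}
\p_tu=\Delta u+A_u(\nabla u,\nabla u).
\end{equation}
By a \textbf{weak flow} starting from $u_0\in W^{1,2}_\loc(\R^n,M)$ we mean $u\in W^{1,2}_\loc(\R^n\times[0,\infty),M)$ such that
\begin{itemize}
\item \eqref{eq:flow} holds in distributions;
\item $u(\cdot,t)\to u_0$ in $W^{1,2}_\loc$ as $t\to0$;
\item for each $T$, the integrals $\int_{B_1(x)}|\nabla u(\cdot,t)|^2$ and $\int_0^T\int_{B_1(x)}|\p_tu|^2$ are bounded uniformly in $x\in\R^n$ and $t\leq T$.
\end{itemize}
The last condition excludes solutions of Tychonoff type. We call $u$ \textbf{stationary} if, with $e=\frac12|\nabla u|^2$,
\begin{equation}\label{eq:stat}
\operatorname{div}(\nabla u\otimes\nabla u-eI)=\langle\p_tu,\nabla u\rangle,\qquad \p_te+|\p_tu|^2=\operatorname{div}\langle\p_tu,\nabla u\rangle
\end{equation}
in distributions for $t>0$. These identities give Feldman's parabolic stationary condition \cite{Fe} with equality. They also imply Struwe's monotonicity formula \cite{St88}.

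Weak solutions are not unique in general, by Coron \cite{Co} and Bethuel--Coron--Ghidaglia--Soyeur \cite{BCGS}. On closed surfaces, Freire \cite{Fr} showed that monotonicity of the energy restores uniqueness. This led to the following problem \cite{St96}; see also \cite{Li}.

\begin{question}[Struwe]
In higher dimensions, does the monotonicity formula, or the parabolic stationary condition, single out one weak solution for each initial map?
\end{question}

Equivariant counterexamples are due to Hong \cite{Ho}, Germain--Rupflin \cite{GR} and Germain--Ghoul--Miura \cite{GGM}. Recently X.~Li \cite{Li} removed the symmetry of the data when the target is a closed hemisphere. All these examples use an equator of a rotationally symmetric target. In the other direction, Deruelle \cite{De} proved uniqueness of suitable smooth flows from $0$-homogeneous data when $\sec_M\leq0$. We settle the question on $\R^n$ for all closed targets.

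As in \cite{Li}, a $0$-homogeneous map is called \textbf{regular} if it is smooth on $\R^n\setminus\{0\}$. A flow is \textbf{expanding} if $u(x,t)=U(x/\sqrt t)$, and $U$ is then called an \textbf{expander}.

\begin{thm}\label{thm:main}
Fix $n\geq3$ and a closed target $M$. The following are equivalent.
\begin{enumerate}
\item $\sec_M\leq0$.
\item At most one weak flow starts from each $u_0\in W^{1,2}_\loc(\R^n,M)$.
\item At most one stationary expanding weak flow starts from each regular $0$-homogeneous map $u_0:\R^n\to M$.
\end{enumerate}
When (1) fails, (3) is violated by two expanders that are smooth outside a compact set of Hausdorff dimension at most $n-3$.
\end{thm}

The new content is (3)$\Rightarrow$(1). Expanders are critical points of the weighted energy
$$\bE(U)=\frac12\int|\nabla U|^2\dif\mu,\qquad \dif\mu=e^{|x|^2/4}\dif x.$$
We call $U$ \textbf{minimizing} if it minimizes $\bE$ on every ball for its boundary values. If $M$ has conjugate points, an unstable geodesic gives an unstable expander, and the implication is short. The main case is that of targets whose geodesics are all stable. There we prove more.

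\begin{thm}\label{thm:min}
Let $n\geq3$. Suppose that $M$ has no conjugate points and that some sectional curvature of $M$ is positive. Then some regular $0$-homogeneous map is the initial value of two stationary expanding flows with different minimizing expanders. If $M$ has no focal points, both expanders are smooth.
\end{thm}

\begin{ex}
Gulliver \cite{Gu} constructed closed manifolds without focal points whose curvature takes both signs. For such targets, smooth maps from closed domains flow smoothly for all time; see \cite{LZ,Di}. There are no harmonic spheres, and hence no non-constant regular $0$-homogeneous harmonic maps. Uniqueness nevertheless fails, even among smooth minimizing expanders.
\end{ex}

Struwe posed his question for compact domains. In that setting we have the following.

\begin{thm}\label{thm:torus}
Let $n\geq3$ and suppose that some sectional curvature of $M$ is positive. Assume either that $M$ has conjugate points, or that all smooth harmonic maps $S^j\to M$ with $2\leq j\leq n-1$ are constant. Then a flat torus $\mathbb T^n$ carries two different smooth harmonic map flows $\mathbb T^n\times(0,T]\to M$ that converge in $W^{1,2}$, as $t\to0$, to the same map. This map is smooth away from one point.
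\end{thm}

\begin{rmk}
The alternative in Theorem \ref{thm:torus} holds for every surface and every target without focal points. For targets that have no conjugate points but carry a harmonic sphere, we prove non-uniqueness only on $\R^n$. We do not know whether our expanders are smooth in that case.
\end{rmk}

\subsection{Related history on uniqueness and expanders}
The theory for non-positively curved targets goes back to Eells--Sampson \cite{ES} and Hartman \cite{Ha}. Theorem \ref{thm:main} is a converse to its uniqueness part. J\"ager--Kaul \cite{JK} found a maximum principle that allows positive curvature inside a regular ball. From it, Li \cite{Li} deduced uniqueness for smooth flows that start from regular $0$-homogeneous data and stay in such a ball.

For general targets, weak flows were constructed by Chen--Struwe \cite{CS} and weak expanders by Deruelle--Lamm \cite{DL}. The relative energy of expanders, suggested by Ilmanen, was developed in \cite{De}. Unstable self-similar solutions appear as a source of non-uniqueness in \cite{GGM} and in the work of Jia--\v Sver\'ak \cite{JS}.

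\subsection{Sketch of proofs}
Suppose that $M$ has no conjugate points and that minimizing expanders are unique. We use initial maps that vary along three geodesics in three small caps of $S^{n-1}$ and are constant elsewhere. A Runge theorem lets us choose the profiles so that each geodesic pulls the expander at many points of a prescribed sphere. In the limit, each pull becomes a Busemann function added to the energy. The problem then reduces to a finite-dimensional one, for one or two points of the universal cover joined by springs.

Uniqueness makes the minimizer depend continuously on the three pulls. Brouwer's theorem then forces certain critical points of the reduced problem to be global minima. With one point, this shows that distance functions are convex. With two points, it excludes positive curvature. The passage to the torus adapts the concatenation argument of \cite[Section 4]{Li}.

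Several ingredients have classical models. The Runge theorem is proved by the duality method of Lax \cite{La} and Malgrange. It needs wedges wider than $90^\circ$, the angle in Escauriaza's counterexample to backward uniqueness (see \cite{LS}); this is why we use only three geodesics. The limit of many small sources follows Cioranescu--Murat \cite{CM}. The use of Brouwer's theorem is modeled on fixed point proofs that Chebyshev sets are convex; see \cite{Kl}.

\subsection{Organization of paper}
Section \ref{sec:pre} treats minimizing expanders, non-positively curved targets and Busemann functions. Theorems \ref{thm:main} and \ref{thm:min} are proved in Section \ref{sec:main}, and Theorem \ref{thm:torus} in Section \ref{sec:torus}.

\section{Preliminaries}\label{sec:pre}
Throughout, $n\geq3$ and $\|\cdot\|$ is the norm of $L^2(\mu)$. The operator $\cL=\Delta+\frac12x\cdot\nabla$ is symmetric with respect to $\mu$. Put $\varrho(r)=|S^{n-1}|r^{n-1}e^{r^2/4}$. If $r_0\geq0$ and $F(r)\to0$ as $r\to\infty$, then
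\begin{equation}\label{eq:hardy}
\int_{r_0}^\infty F^2\varrho\dif r\leq\int_{r_0}^\infty (F')^2\varrho\dif r.
\end{equation}
For $F$ vanishing at large $r$, this follows by expanding $\int(F'+rF/2)^2\varrho\geq0$. The general case follows by truncation. In particular the completion $\cH$ of $C_c^\infty(\R^n)$ under $\|\nabla F\|$ embeds in $L^2(\mu)$.

For $g\in C^\infty(S^{n-1})$, let $\varphi_g$ be the time-one heat evolution of $g(x/|x|)$. Then $\cL\varphi_g=0$ and $|\nabla^k\varphi_g|\leq C_k(1+|x|)^{-k}$. Hence $\p_r\varphi_g=O(r^{-3})$.

Let $\tM$ be the universal cover of $M$, with distance $d$. A map $U$ into $\tM$ is in $W^{1,2}_\loc$ if $F\circ U$ is so for every Lipschitz function $F$. We use the following standard facts.
\begin{itemize}
\item On a simply connected domain, $W^{1,2}_\loc$ maps into $M$ lift to $W^{1,2}_\loc$ maps into $\tM$. On a connected domain, two such lifts differ by a deck transformation \cite{BC}.
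\item If $\nabla U_l$ and $d(p,U_l)$ are bounded in $L^2_\loc$, a subsequence converges almost everywhere. The energy is lower semicontinuous, and traces on spheres converge in measure.
\end{itemize}
A lift and its projection are denoted by the same letter.

\subsection{Minimizing expanders}
A minimizing expander is an energy minimizing map for the metric $e^{|x|^2/(2(n-2))}\delta$. By Schoen--Uhlenbeck \cite{SU}, it satisfies the small energy gradient estimate and is smooth off a closed set of dimension at most $n-3$. It is smooth everywhere if $M$ has no non-constant harmonic $S^j$ with $2\leq j\leq n-1$. By Luckhaus \cite{Lu}, minimizers with locally bounded energy subconverge strongly in $W^{1,2}_\loc$ to a minimizer.

\begin{defn}
Let $u_0$ be a regular $0$-homogeneous map. A \textbf{model} for $u_0$ is a Lipschitz map $U^0:\R^n\to M$ such that $|\nabla U^0|\leq C/(1+|x|)$ and $U^0(\cdot/\sqrt t)\to u_0$ in $W^{1,2}_\loc$ as $t\to0$. A minimizing expander $U$ is \textbf{admissible} for $u_0$ if, for some model,
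\begin{equation}\label{eq:adm}
|U-U^0|+(|\nabla U|-|\nabla U^0|)_+\in L^2(\mu).
\end{equation}
\end{defn}

\begin{lem}\label{lem:adm}
If $U$ is admissible for $u_0$, then $u(x,t)=U(x/\sqrt t)$ is a stationary weak flow starting from $u_0$. Outside a compact set, $U$ is smooth and $|\nabla U|\leq C/|x|$. Moreover, $u$ is smooth up to $t=0$ away from the origin.
\end{lem}
\begin{proof}
At $t=1$ we have $\p_tu=-\frac12x\cdot\nabla U$ and $\p_te=-e-\frac12x\cdot\nabla e$. Varying the domain in $\bE$ by the fields $e^{-|x|^2/4}X$, $X\in C_c^\infty$, gives the first identity in \eqref{eq:stat}. Contracting it with $x/2$ gives the second.

Put $u^0=U^0(x/\sqrt t)$. By \eqref{eq:adm} and scaling,
$$\int|u-u^0|^2\dif x\leq Ct^{n/2},\qquad\int(|\nabla u|-|\nabla u^0|)_+^2\dif x\leq Ct^{(n-2)/2}.$$
This gives the uniform local energy bound. It also gives weak convergence to $u_0$ with convergence of local energies, hence strong convergence. The bound on $\p_tu$ follows from the second identity in \eqref{eq:stat}.

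For large $|x_0|$, the mean of $|\nabla U|^2$ over $B_{1/|x_0|}(x_0)$ is at most $C|x_0|^{-2}$. After rescaling this ball to unit size and normalizing, the weight is uniformly smooth and positive. The small energy estimate gives $|\nabla U(x_0)|\leq C/|x_0|$. The last assertion now follows from parabolic regularity.
\end{proof}

\subsection{Non-positively curved targets}
The next statement follows from the classical convexity argument, which we include for completeness.

\begin{prop}\label{prop:npc}
If $\sec_M\leq0$, two weak flows with the same initial map coincide.
\end{prop}
\begin{proof}
Lift the flows $u_1,u_2$. Their initial traces are $W^{1,2}_\loc$ lifts of one map, so we may assume that they agree. The function $\psi=\sqrt{1+d^2}-1$ is smooth and convex on $\tM\times\tM$. Its gradient and Hessian are bounded, because the curvature is bounded. We may therefore test the equations with cutoffs times $\nabla\psi(u_1,u_2)$, and find $(\p_t-\Delta)\psi(u_1,u_2)\leq0$.

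This subsolution vanishes initially. By the bound on $\p_tu_i$, it is uniformly locally integrable on bounded time intervals. Testing with $\exp(-\sqrt{1+|x|^2})$ and applying Gronwall's inequality shows that it is zero.
\end{proof}

\subsection{Busemann functions}
Assume here that $M$ has no conjugate points. Then every $\exp_p:T_p\tM\to\tM$ is a diffeomorphism, and every geodesic of $\tM$ minimizes. See \cite{Es} for background. For a unit vector $\xi\in T_p\tM$ and $L>0$, put
$$\beta_\xi^L=d(\cdot,\exp_pL\xi)-L,\qquad H_L(\xi)=\Hess\beta^L_\xi(p).$$
By the triangle inequality, $\beta^L_\xi$ is non-increasing in $L$ and $\beta_\xi^L\geq-\beta^1_{-\xi}$. All these functions vanish at $p$. Hence $H_L(\xi)$ is non-increasing in $L$, and $|H_L|\leq\Lambda$ for $L\geq1$, where $\Lambda=\Lambda(M)\geq1$.

The Busemann function $b_\xi=\lim_L\beta^L_\xi$ is therefore $C^{1,1}$, with unit gradient and Hessian bounded by $\Lambda$. The same holds for locally uniform limits of Busemann functions. For $v\in T_p\tM$, set $P_v=|v|b_{v/|v|}$ and $P_0=0$. For $\sigma\in\R$ and $Y\in T_p\tM$,
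\begin{equation}\label{eq:P}
|\nabla P_v|=|v|,\qquad P_v(\exp_p\sigma v)=-\sigma|v|^2,\qquad |P_v(\exp_pY)+\langle v,Y\rangle|\leq\Lambda|v||Y|^2.
\end{equation}
We have $b_\xi\leq\beta^L_\xi$ and $H_L(\xi)\xi=0$. So for $v\neq0$, $L\geq1$ and a unit vector $V\in T_p\tM$,
\begin{equation}\label{eq:upper}
\begin{gathered}
P_v(\exp_ptV)\leq-t\langle v,V\rangle+\tfrac12t^2|v|H_L(v/|v|)(V,V)+o(t^2),\\
|v|H_L(v/|v|)(V,V)\leq\Lambda|v\wedge V|^2/|v|.
\end{gathered}
\end{equation}

We cannot assume that $b_\xi$ depends continuously on $\xi$. The following lemma is a substitute.

\begin{lem}\label{lem:baire}
Let $\cO$ be a non-empty open subset of the unit tangent bundle of $\tM$, and let $\varepsilon>0$. There are $L$ and a non-empty open set $\cO'\subset\cO$ such that
$$0\leq\beta^L_\xi-b_\xi\leq\varepsilon\,d(p,\cdot)^2\quad\text{on }\tM$$
for every $\xi\in\cO'$, where $p$ is the foot point of $\xi$.
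\end{lem}
\begin{proof}
The functions $H_L$ are continuous and converge pointwise. By Baire's theorem there are $L_1\geq1$ and a non-empty open $\cO_1\subset\cO$ on which $|H_L-H_{L_1}|\leq\varepsilon/3$ for all $L\geq L_1$. After shrinking $\cO_1$, we have $|H_L(\xi)-H_{L'}(\xi')|\leq\varepsilon$ whenever $L,L'\geq L_1$ and $\xi,\xi'\in\cO_1$ have the same foot point.

By the Hessian bound, there are a smaller non-empty open set $\cO_2$ and $r\in(0,1)$ such that $-\nabla\beta_\xi^L\in\cO_1$ on $B_r(p)$ for $\xi\in\cO_2$ and $L\geq L_1+1$. On this ball $\Hess\beta^L_\xi=H_{L''}(-\nabla\beta^L_\xi)$ with $L''\geq L_1$. Taylor's formula gives
\begin{equation}\label{eq:gap}
\beta^L_\xi-\beta^{L'}_\xi\leq\varepsilon\,d(p,\cdot)^2\quad\text{for all }L'\geq L
\end{equation}
on $B_r(p)$. The Lipschitz bound gives \eqref{eq:gap} outside $B_{2/\varepsilon}(p)$. On the remaining compact set it holds once $L$ is large, depending on $\xi$. Thus $\cO_2$ is the union over $L\in\mathbb N$ of the relatively closed sets of $\xi$ for which \eqref{eq:gap} holds on all of $\tM$. Apply Baire's theorem again.
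\end{proof}

The next lemma is a standard property of manifolds without focal points.

\begin{lem}\label{lem:convex}
Suppose that all distance functions $d(q,\cdot)$ on $\tM$ are convex. Then $\eta\mapsto P_\eta$ is continuous from $T\tM$ to $C^1_\loc$. For any $p\in\tM$, the vector $v=-\nabla P_\eta(p)$ satisfies $P_v=P_\eta+\mathrm{const}$.
\end{lem}
\begin{proof}
Let $h_1,h_2$ be locally uniform limits of Busemann functions; they are convex. We claim that $h_1-h_2$ is constant if both decrease at unit rate along one geodesic ray $\gamma$. An integral curve $\alpha$ of $-\nabla h_2$ is a unit speed geodesic. By convexity of $h_2$ and the first variation formula, $d(\alpha(t),\gamma(t))$ is non-increasing. So $h_1(\alpha(t))\leq C-t$ for $t\geq0$. The left side is convex with slope at least $-1$, and its slope must therefore be $-1$. Hence $\nabla h_1=\nabla h_2$, which proves the claim.

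If $\xi_l\to\xi$, every subsequential limit of $b_{\xi_l}$ decreases at unit rate along the ray of $\xi$, and so equals $b_\xi$. This gives continuity. For the second assertion, apply the claim to the integral curve through $p$.
\end{proof}

\section{Existence of distinct expanders}\label{sec:main}

\subsection{Targets with conjugate points}

\begin{prop}\label{prop:conj}
Suppose that $M$ has conjugate points. Then some regular $0$-homogeneous map $u_0$ has a smooth unstable expander $U$ that is a model for it. It also has an admissible minimizing expander $U'\neq U$.
\end{prop}
\begin{proof}
There are a unit speed geodesic $\gamma:\R\to M$ and a compactly supported field $V$ along $\gamma$ with index form $I(V)<0$. Let $\varphi=\varphi_g$ for $g=x_1/|x|$. It is odd in $x_1$, and $\p_1\varphi>0$. For $a>0$, the map $U=\gamma(a\varphi)$ is a smooth expander and a model for $u_0=\gamma(ax_1/|x|)$.

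Fix $\chi\in C_c^\infty(\R^n)$ with $\chi(0)\neq0$. The field $\chi V(a\varphi)$ is supported in a set of measure $O(1/a)$. By the coarea formula, the second variation of $\bE$ in this direction is
$$aI(V)\int_{\{x_1=0\}}\chi^2|\nabla\varphi|e^{|x|^2/4}+o(a).$$
Fix $a$ so large that this is negative.

Now minimize
$$J(w)=\frac12\|\nabla w\|^2-\int\langle\cL U,w\rangle\dif\mu$$
over $w\in\cH^N$ with $U+w\in M$ almost everywhere. Since $\cL U$ is normal to $M$, we have $|\langle\cL U,w\rangle|\leq C|w|^2/(1+|x|^2)$. The functions $w$ are uniformly bounded. So \eqref{eq:hardy} and Rellich's theorem show that $J$ is coercive and weakly lower semicontinuous. Let $w$ be a minimizer.

Compactly supported changes alter $J$ and $\bE$ by the same amount. Thus $U'=U+w$ is minimizing and satisfies \eqref{eq:adm}. It differs from $U$ because $U$ is unstable.
\end{proof}

\subsection{A Runge theorem in a wedge}
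Write $x=(z,x'')\in\mathbb C\times\R^{n-2}$ and
$$W(\alpha,R)=\{|z|>R,\ |\arg z|<\alpha\}.$$
Given $R\geq2$, fix a smooth cutoff $\zeta=\zeta_1(\arg z)\zeta_2(|z|)$ that equals $1$ on $W(50^\circ,R+2)$ and $0$ outside $W(55^\circ,R+1)$, with $\zeta_2$ non-decreasing. Let $\mathcal C\subset S^{n-1}$ be the open cap of radius $2^\circ$ about $e_1$.

\begin{lem}\label{lem:runge}
Let $\cN\supset W(56^\circ,R)$ be open and connected, $f\in C_c^\infty(\cN)$ and $\delta>0$. There are $g\in C_c^\infty(\mathcal C)$ and $\psi\in C_c^\infty(\cN)$ such that
$$\Big|\int\big(\cL(\zeta\varphi_g+\psi)-f\big)h\dif\mu\Big|\leq\delta\|\nabla h\|\quad\text{for all }h\in\cH.$$
\end{lem}
\begin{proof}
We have $e^{|x|^2/8}\varphi_g=c_n\int g(\omega)\Phi_\omega\dif\omega$, where
$$\Phi_y(x)=e^{-|x|^2/8}\int_0^\infty e^{ry\cdot x/2-r^2|y|^2/4}r^{n-1}\dif r.$$
On $\{\zeta<1\}$ we have $\omega\cdot x\leq|x|\cos48^\circ+C$ for $\omega\in\mathcal C$. Since $\cos^248^\circ<\frac12$, the function $\Phi_\omega$ and all its derivatives have Gaussian decay there. In particular $\cL(\zeta\varphi_g)\in L^2(\mu)$.

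By the Hahn--Banach theorem, it suffices to show that any $h\in\cH$ orthogonal in $L^2(\mu)$ to all $\cL(\zeta\varphi_g+\psi)$ vanishes on $\cN$. Such an $h$ solves $\cL h=0$ in $\cN$, so it is analytic there. It is enough to prove that $h=0$ on the wedge. The function $F=e^{|x|^2/8}h\in L^2(\R^n)$ satisfies
$$\Big(-\Delta+\frac{|x|^2}{16}+\frac n4\Big)F=0\ \text{ in }W(56^\circ,R),\qquad\int F\,[\Delta,\zeta]\Phi_y\dif x=0.$$
The second relation holds for $y\in\mathcal C$, and by homogeneity for all $y$ near $e_1$.

\emph{Reduction to the plane.} Put $\mathcal K=-\Delta_z+|z|^2/16$. For $\omega\in S^1$ and integers $j\geq0$, put
$$\phi_{j,\omega}(z)=e^{-|z|^2/8}\int_0^\infty e^{r\omega\cdot z/2-r^2/4}r^j\dif r.$$
Then $(\mathcal K+j/2)\phi_{j,\omega}=0$. The generating function of the Hermite polynomials gives
$$\p_{y''}^\beta\Phi_y\big|_{y=(\omega,0)}=\phi_{m,\omega}(z)\eta_\beta(x''),\qquad m=n-1+|\beta|.$$
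Here the $\eta_\beta$ form an orthogonal basis of $L^2(\R^{n-2})$, and they are eigenfunctions of $-\Delta+|x''|^2/16$ with eigenvalues $(n-2)/4+|\beta|/2$.

Fix $\beta$ and let $F_\beta=\int F\eta_\beta\dif x''$. It solves $(\mathcal K+m/2)F_\beta=0$ in the planar wedge. By interior estimates, all its derivatives grow at most polynomially on $\supp\zeta$. The function $\lambda=(\mathcal K+m/2)(\zeta F_\beta)$ is supported in $\supp\nabla\zeta$. Since $[\Delta,\zeta]$ is antisymmetric, $\int\lambda\phi_{m,\omega}=0$ for $\omega$ near $e_1$.

\emph{Reduction to $m=0$.} Let $a=\p_1+z_1/4$ and $a^*=-\p_1+z_1/4$. Then
$$a\phi_{j,\omega}=\tfrac12\omega_1\phi_{j+1,\omega},\qquad\mathcal Ka^*=a^*(\mathcal K+\tfrac12).$$
Hence $G=(a^*)^m(\zeta F_\beta)$ satisfies $\mathcal KG=(a^*)^m\lambda$, and $\int(\mathcal KG)\phi_{0,\omega}=0$. The function $\phi_{0,-\omega}$ has Gaussian decay on all of $\supp\zeta$. So integration by parts also gives $\int(\mathcal KG)\phi_{0,-\omega}=0$. Finally,
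$$\phi_{0,\omega}+\phi_{0,-\omega}=2\sqrt\pi\exp\big(\operatorname{Re}(z^2\bar\omega^2)/8\big).$$

\emph{Conclusion.} In the Levi-Civita variable $w=z^2/8$ we have $\mathcal K=|\mathrm dw/\mathrm dz|^2(1-\Delta_w)$. Regard $G$ as a function of $w$, extended by zero, and put $G_1=(1-\Delta_w)G$. Both have polynomial growth. The support of $G_1$ lies in the union of a compact set and $\{|\arg w|\geq100^\circ\}$, hence in $\{w_1\leq C_0-c|w|\}$ for some $C_0,c>0$. We have shown that $\int G_1e^{k\cdot w}\dif w=0$ for unit vectors $k$ near $e_1$. Therefore
$$\xi\longmapsto\int G_1(w)e^{\sqrt{1+\xi^2}\,w_1-i\xi w_2}\dif w,$$
which is holomorphic near the real axis, vanishes for small imaginary $\xi$. It thus vanishes on $\R$.

Now $G$ is the convolution of $G_1$ with the fundamental solution
$$\frac1{4\pi}\int_\R e^{-\sqrt{1+\xi^2}|w_1|+i\xi w_2}\frac{\mathrm d\xi}{\sqrt{1+\xi^2}}.$$
By Fubini's theorem, $G=0$ for $w_1>C_0$. So $(a^*)^mF_\beta=0$ on an open union of half-lines parallel to $e_1$. On each of them $F_\beta$ is $e^{z_1^2/8}$ times a polynomial, and polynomial growth forces it to vanish. By analyticity $F_\beta=0$ in the planar wedge. This holds for every $\beta$, so $h=0$ on $W(56^\circ,R)$.
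\end{proof}

\subsection{A consequence of uniqueness}
In this subsection and the next, $M$ has no conjugate points. We study the hypothesis
\begin{equation}\label{eq:U}\tag{U}
\text{no regular $0$-homogeneous map has two admissible minimizing expanders.}
\end{equation}

Fix $p\in\tM$, $k\in\{1,2\}$, constants $\kappa_1,\dots,\kappa_k>0$ and a map $j:\{1,2,3\}\to\{1,\dots,k\}$. For $y\in\tM^k$ and $v\in(T_p\tM)^3$, put $y_0=p$ and
$$S(y)=\frac12\sum_{l=1}^k\kappa_ld(y_{l-1},y_l)^2,\qquad\cE_v(y)=S(y)+\sum_{i=1}^3P_{v_i}(y_{j(i)}).$$
Choose radii $\infty=r_0>r_1>\dots>r_k>0$ with $\int_{r_l}^{r_{l-1}}\varrho^{-1}=\kappa_l^{-1}$. This is possible because $\varrho^{-1}$ is integrable at infinity but not at $0$.

The \textbf{trace} of $u:\R^n\to\tM$ is the map $y:S^{n-1}\to\tM^k$ given by $y(\omega)=(u(r_l\omega))_{l}$. If $u\to p$ along almost every ray, the Cauchy--Schwarz inequality on rays gives
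\begin{equation}\label{eq:slice}
\bE(u)\geq\fint S(y)+\bA(u),
\end{equation}
where $\bA(u)$ is the contribution of the angular derivatives to $\bE(u)$.

\begin{prop}\label{prop:fixed}
Assume \eqref{eq:U}. Let $\Theta$ assign an element of $(T_p\tM)^3$ to each measurable map $S^{n-1}\to\tM^k$. Suppose that $\Theta$ is bounded, and continuous under convergence in measure. Then there is $u\in W^{1,2}_\loc(\R^n,\tM)$, tending to $p$ along almost every ray, whose trace $y$ satisfies
\begin{equation}\label{eq:fixed}
\bE(u)+\sum_{i=1}^3\fint Q_i(y_{j(i)})\leq\inf_{\tM^k}\cE_v,\qquad v=\Theta(y).
\end{equation}
Here $Q_i$ is the locally uniform limit of $P_{v_i^l}$, for some sequence $v^l\to v$ in the range of $\Theta$.
\end{prop}
\begin{proof}
Let $\mathcal V$ be a closed ball containing the range of $\Theta$. There are two small parameters, $\ell$ and $\delta$. We let $\delta\to0$ first and $\ell\to0$ afterwards. All constants are uniform for $v\in\mathcal V$.

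\emph{Step 1. Poles and wedges.} Put $s=\ell^{1+1/n}$ and $R=1/\ell$. For each $i$, divide $\Sigma_i=\p B_{r_{j(i)}}$ into cells of diameter at most $C\ell$, whose normalized measures $m_\alpha$ are comparable to $\ell^{n-1}$. Pick a pole $x_\alpha$ in each cell, so that all poles of the three families are at least $\ell$ apart.

Let $G_\alpha$ be the Dirichlet Green function of $\cL$ on $B_\alpha=B_s(x_\alpha)$ with pole $x_\alpha$, extended by zero. Put $\Psi_i^0=\sum m_\alpha G_\alpha$, summed over the $i$th family. Then
$$(\cL\Psi_i^0)\mu=\nu_i-\sum m_\alpha\delta_{x_\alpha},$$
where $\nu_i$ has mass $m_\alpha$ and density at most $Cm_\alpha s^{1-n}$ on each $\p B_\alpha$. For $L>0$ and $F\in W^{1,2}_\loc$,
\begin{gather}
\int_{B_\alpha\cap\{\Psi_i^0<L\}}|\nabla\Psi_i^0|^2\dif\mu=Lm_\alpha,\label{eq:flux}\\
\Big|\int F\dif\nu_i-\fint_{\Sigma_i}F\Big|\leq C\ell^{1/n}\|\nabla F\|_{L^2(B_{2r_1})}.\label{eq:equi}
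\end{gather}
The first formula holds because the flux through each level set is $m_\alpha$. For the second, compare the $\nu_i$-mean of $F$ on $\p B_\alpha$, and its mean on the cell, with its mean on $B_{C\ell}(x_\alpha)$. By the trace and Sobolev--Poincar\'e inequalities, each difference is at most $Cs^{1-n/2}\|\nabla F\|_{L^2(B_{C\ell}(x_\alpha))}$. Multiply by $m_\alpha$, sum, and use $s^{1-n/2}\ell^{(n-1)/2}=\ell^{1/n}$.

Let $W_i\subset W_i'$ be the rotations of $W(56^\circ,R)\subset W(58^\circ,R-1)$ by $(i-1)120^\circ$ in the $z$-plane. They miss the gap
$$\cG=\{|\arg z-60^\circ|<1^\circ,\ |x|>2r_1\}.$$
Join each pole of the $i$th family to $W_i$ by a polygonal arc, and let $\Gamma_i$ be the union of these arcs. Let $O_i$ be the union of $W_i'$ with a thin neighborhood of $\Gamma_i$ and of the closed balls of the $i$th family. Since $n\geq3$, we can arrange that the connected open sets $O_i$ are disjoint from each other and from $\cG$.

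Fix a cutoff $\chi_i$ with bounded gradient that equals $1$ near $\overline{W_i}$, $\Gamma_i$ and these balls. Take it to vanish outside the union of $W_i'$ and a compact subset of $O_i$. Apply \eqref{eq:hardy} on the rays of $W_i'$, and the Poincar\'e inequality on bounded connected subdomains of $O_i$. This gives
\begin{equation}\label{eq:poincare}
\|\nabla(\chi_iF)\|\leq C_\ell\|\nabla F\|_{L^2(O_i,\mu)}\quad\text{if $F$ vanishes on $O_i$ for large $|x|$.}
\end{equation}

\emph{Step 2. The initial maps.} Let $\cN_i$ be the union of $W_i$ and the $\delta$-neighborhood of $\Gamma_i$. Cut off $\Psi_i^0$ near its poles, inside $\cN_i$. This replaces the Dirac masses by an element of $C_c^\infty(\cN_i)$, which we cancel approximately by Lemma \ref{lem:runge}. We obtain a Lipschitz function $\Psi_i$, equal to $\Psi_i^0$ outside $\cN_i$, with
\begin{equation}\label{eq:Psi}
(\cL\Psi_i)\mu=\nu_i+\mathcal R_i,\qquad\|\mathcal R_i\|_{\cH^*}\leq\delta.
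\end{equation}
Outside a compact set, $\Psi_i$ is the rotated cutoff $\zeta$ times some $\varphi_{g_i}$. Thus $\Psi_i-\varphi_{g_i}$ and its gradient have Gaussian decay. Also $\int_0^\infty|\p_r\Psi_i|\dif r$ is bounded uniformly over all rays.

For $v\in\mathcal V$ define
$$U^0_v=\exp_p\Big(\sum\Psi_iv_i\Big),\qquad u_0^v=\exp_p\Big(\sum g_i(x/|x|)v_i\Big).$$
Then $u_0^v$ is a regular $0$-homogeneous map and $U_v^0$ is a model for it. The $\Psi_i$ have disjoint supports, so $|\nabla U_v^0|^2=\sum|v_i|^2|\nabla\Psi_i|^2$.

\emph{Step 3. Minimizers.} For $\rho>R$, let $U$ minimize $\bE$ on $B_\rho$ among $M$-valued maps with boundary values $U^0_v$. Extend and lift it so that $U=U_v^0$ outside $B_\rho$. Set
$$Z=\nabla U+\sum\nabla P_{v_i}(U)\otimes\nabla\Psi_i,\qquad D_i=P_{v_i}(U)+|v_i|^2\Psi_i.$$
By \eqref{eq:P}, we have $|\nabla D_i|\leq|v_i||Z|$ on $O_i$ and $D_i=0$ on $O_i\setminus B_\rho$. Expanding $|Z|^2$ gives
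\begin{equation}\label{eq:calib}
\tfrac12\big(|\nabla U|^2-|\nabla U_v^0|^2\big)=\tfrac12|Z|^2-\sum\nabla D_i\cdot\nabla\Psi_i.
\end{equation}

We next build competitors. Fix $L>0$. Let $\sigma\mapsto T_i(q,\sigma)$, $0\leq\sigma\leq L$, be the constant speed geodesic from $q$ to $\exp_pLv_i$. For $\sigma\geq L$ put $T_i(q,\sigma)=\exp_p\sigma v_i$. Let $w:\R^n\to\tM$ be Lipschitz and equal to $p$ outside a compact subset of $B_R$. Define $w_v=T_i(w,\Psi_i^0)$ on the balls of the $i$th family and $w_v=w$ elsewhere. Put
$$I_v(w)=\frac12\int\Big(|\nabla w_v|^2-\sum|v_i|^2|\nabla\Psi_i^0|^2\Big)\dif\mu.$$
The integrand vanishes where some $\Psi_i^0\geq L$, and on open sets where $w=p$.

Suppose that $w=p$ near $\bigcup\Gamma_i$. For small $\delta$, the map equal to $U^0_v$ on $\bigcup\cN_i$ and to $w_v$ elsewhere is a Lipschitz competitor. Its energy on $B_\rho$ is that of $U_v^0$ plus $I_v(w)$. By \eqref{eq:calib} and \eqref{eq:Psi},
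$$\frac12\|Z\|^2+\sum\int D_i\dif\nu_i+\sum\langle\mathcal R_i,\chi_iD_i\rangle\leq I_v(w).$$
By \eqref{eq:poincare}, the two sums are bounded by $C_\ell\|Z\|$ and $C_\ell\delta\|Z\|$. Taking $w\equiv p$ bounds $\|Z\|$. On $\cG$ we have $Z=\nabla U$, so \eqref{eq:hardy} applies there. We obtain
\begin{gather}
\|Z\|+\sum\|\nabla(\chi_iD_i)\|+\|d(p,U)\|_{L^2(\cG,\mu)}\leq C_\ell,\label{eq:bounds}\\
\frac12\|Z\|^2+\sum\int D_i\dif\nu_i\leq I_v(w)+C_\ell\delta.\label{eq:compare}
\end{gather}
The constant $C_\ell$ depends on neither $\delta$ nor $\rho$.

Along almost every ray, the first variation formula and $|\Hess P_{v_i}|\leq\Lambda|v_i|$ show that $F=d(U,U_v^0)$ satisfies
$$|F'|\leq|Z|+\Lambda F\sum|v_i||\p_r\Psi_i|.$$
Gronwall's inequality gives $F(r)\leq C_{\ell,\delta}\int_r^\infty|Z|$. By \eqref{eq:hardy}, and since $|\nabla U|\leq|\nabla U_v^0|+|Z|$,
\begin{equation}\label{eq:tail}
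\|d(U,U_v^0)\|+\|(|\nabla U|-|\nabla U_v^0|)_+\|\leq C_{\ell,\delta}.
\end{equation}
Let $\rho\to\infty$ along a subsequence. We get an admissible minimizing expander $U_v$ for $u_0^v$ that satisfies \eqref{eq:bounds}--\eqref{eq:tail}.

If $v^l\to v$, then by \eqref{eq:tail} and Luckhaus' theorem $U_{v^l}$ subconverges to an admissible minimizing expander for $u_0^v$. By \eqref{eq:U} its projection is that of $U_v$. The lifts also agree, because both satisfy \eqref{eq:tail} and $\mu(\R^n)=\infty$. Hence the trace $y_v$ of $U_v$ depends continuously on $v$. Brouwer's theorem gives $v^\delta\in\mathcal V$ with $v^\delta=\Theta(y_{v^\delta})$.

\emph{Step 4. The limit $\delta\to0$.} Along a subsequence, $v^\delta\to v$ and $P_{v_i^\delta}\to Q_i$ locally uniformly. Consider the connected open set $\Omega=\R^n\setminus\bigcup(\Gamma_i\cup\overline{W_i})$. On each of its compact subsets, $\Psi_i=\Psi_i^0$ for small $\delta$. So \eqref{eq:bounds} and the Poincar\'e inequality bound $\nabla U_{v^\delta}$ and $d(p,U_{v^\delta})$ in $L^2_\loc(\Omega)$.

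A subsequence converges to a map $u_\ell$ with $d(p,u_\ell)\in L^2(\cG,\mu)$. The traces converge in measure, so the trace $y_\ell$ of $u_\ell$ satisfies $v=\Theta(y_\ell)$. Near the balls, $D_i$ converges weakly in $W^{1,2}$ by \eqref{eq:bounds}. Just outside the balls its limit is $Q_i(u_\ell)$. Thus \eqref{eq:compare} yields
\begin{equation}\label{eq:inter}
E_\ell+\sum\int Q_i(u_\ell)\dif\nu_i\leq I_v(w),\qquad E_\ell=\frac12\int_{\Omega\setminus\bigcup B_\alpha}|\nabla u_\ell|^2\dif\mu.
\end{equation}

Arcs have zero $2$-capacity when $n\geq3$. Hence $u_\ell$ is $W^{1,2}$ across $\bigcup\Gamma_i$ outside the balls. Also, \eqref{eq:inter} holds without assuming $w=p$ near the arcs. To see this, replace $w$ by $\exp_p((1-\chi)\exp_p^{-1}w)$, where $0\leq\chi\leq1$, $\chi=1$ near the arcs and $\chi\to0$ in $W^{1,2}$.

\emph{Step 5. The limit $\ell\to0$.} Now $v$ and $Q_i$ depend on $\ell$, and we pass to a subsequence along which they converge. The balls $B_{2s}(x_\alpha)$ are disjoint. So functions extend across the $B_\alpha$ with Dirichlet integral increased by a factor independent of $\ell$.

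Apply this to $d(p,u_\ell)$. By \eqref{eq:hardy} on $\cG$ and the Poincar\'e inequality, the extension has $W^{1,2}$ norm at most $C\sqrt{E_\ell}$ on each fixed ball. By \eqref{eq:equi}, $\int d(p,u_\ell)\dif\nu_i\leq C\sqrt{E_\ell}$. Taking $w\equiv p$ in \eqref{eq:inter} gives $E_\ell\leq C$.

The extensions of $F(u_\ell)$ are therefore bounded in $W^{1,2}_\loc$ for every Lipschitz $F$. The total volume of the balls tends to zero, and so does the area that they cover on the spheres. Hence a subsequence of $u_\ell$ converges locally in measure to some $u\in W^{1,2}_\loc(\R^n,\tM)$, with $\bE(u)\leq\liminf E_\ell$. The traces converge in measure, so $v=\Theta(y)$ in the limit. By \eqref{eq:equi} and compactness of the trace operator,
$$\int Q_i(u_\ell)\dif\nu_i\longrightarrow\fint Q_i(y_{j(i)}).$$
Since $\bE(u)<\infty$, the function $d(p,u)$ has a limit along almost every ray. Finiteness of the angular energy makes this limit constant. It is zero because $d(p,u)\in L^2(\cG,\mu)$.

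It remains to compute the right side of \eqref{eq:inter}. Fix $w$ and $L$, and put
$$P_{v_i}^L=\frac{d(\cdot,\exp_pLv_i)^2-L^2|v_i|^2}{2L}.$$
On $B_\alpha\cap\{\Psi_i^0<L\}$, the integrand of $I_v(w)$, including the factor $\frac12$, is
$$L^{-1}P^L_{v_i}(w)|\nabla\Psi_i^0|^2+O(1+|\nabla\Psi_i^0|).$$
By \eqref{eq:flux}, $I_v(w)\to\bE(w)+\sum\fint_{\Sigma_i}P^L_{v_i}(w)$ as $\ell\to0$. Next let $L\to\infty$, so that $P_{v_i}^L\to P_{v_i}$ locally uniformly.

Finally, given $y'\in\tM^k$, consider the radial map that joins $y'_k,\dots,y'_1,p$ by geodesics on the successive annuli, with speed proportional to $\varrho^{-1}$ on each. It is constant on $B_{r_k}$ and has energy $S(y')$. Cutting it off at a large radius gives maps $w$ with trace $y'$ and $\bE(w)\to S(y')$. This proves \eqref{eq:fixed}. The description of the $Q_i$ follows by a diagonal argument.
\end{proof}

\subsection{From uniqueness to curvature}

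\begin{lem}\label{lem:nofocal}
If \eqref{eq:U} holds, all distance functions on $\tM$ are convex.
\end{lem}
\begin{proof}
Suppose not. Then there are $c>0$, $L_0\geq1$ and a non-empty open set $\cO$ of unit vectors with the following property: each $\xi\in\cO$ has a unit vector $V\perp\xi$ with $H_{L_0}(\xi)(V,V)\leq-c$.

Take $k=1$, $\kappa_1=1$, $\tau=4/c$ and $B=\Lambda\tau^2$. For $\xi\in\cO$ with foot point $p$, put
$$v^0=(\tau\xi,\ BV,\ -BV-\tau\xi).$$
The three vectors sum to zero. So \eqref{eq:upper} gives, for small $t\neq0$,
\begin{equation}\label{eq:neg}
\cE_{v^0}(\exp_ptV)\leq\tfrac12t^2\big(1-c\tau+\Lambda\tau^2/B\big)+o(t^2)<0.
\end{equation}

Constants $C,C_1$ below depend only on $n,M,\tau,B$. We will choose $K$, then $\varepsilon$, then $\theta$. Given $\varepsilon$, take $\cO'$ from Lemma \ref{lem:baire} and fix $\xi\in\cO'$. Let $0\leq\chi\leq1$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $y:S^{n-1}\to\tM$ set
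$$Y=\exp_p^{-1}y,\qquad\bar Y=\fint\chi(|Y|)Y,\qquad\eta^2=\fint\min(|Y|^2,1),\qquad\lambda=(1-\eta/\theta)_+,$$
and define
$$\Theta(y)=\lambda\big(v^0-(K\bar Y,0,0)\big).$$
Note that $|\bar Y|\leq2\eta$. We take $\theta$ so small that, whenever $\eta\leq\theta$, we have $K|\bar Y|\leq1$ and the direction of $\tau\xi-K\bar Y$ lies in $\cO'$.

Let $u,y,v,Q_i$ be given by Proposition \ref{prop:fixed}, and write $E=\bE(u)$. We claim that $E=0$. If $\lambda=0$, then $v=0$ and \eqref{eq:fixed} gives the claim. Assume therefore that $\eta<\theta$. By \eqref{eq:slice}, $\fint|Y|^2\leq2E$.

The second and third components of $\Theta$ have fixed directions, so $Q_2=P_{v_2}$ and $Q_3=P_{v_3}$. Lemma \ref{lem:baire} and the continuity of $\beta^L_\xi$ in $\xi$ give $P_{v_1}-Q_1\leq C\varepsilon\,d(p,\cdot)^2$. Combining \eqref{eq:slice}, \eqref{eq:fixed} and $\inf\cE_v\leq\fint\cE_v(y)$, we get
$$\bA(u)\leq C\varepsilon E.$$
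Apply the Poincar\'e inequality on spheres and the trace inequality on $B_{2r_1}\setminus B_{r_1}$ to $\chi(d(p,u))\exp_p^{-1}u$ minus its spherical means. This gives
$$\fint|\chi(|Y|)Y-\bar Y|^2\leq C\sqrt{\bA(u)E}\leq C\sqrt\varepsilon E.$$
By the Sobolev trace inequality, $|Y|$ has norm at most $C\sqrt E$ in $L^{2(n-1)/(n-2)}$. The set $\{|Y|>1\}$ has normalized measure at most $\theta^2$. So H\"older's inequality on this set yields
\begin{equation}\label{eq:var}
\fint|Y|^2\leq|\bar Y|^2+C\big(\sqrt\varepsilon+\theta^{2/(n-1)}\big)E.
\end{equation}

On the other hand, $\sum v_i=-\lambda K\bar Y$. So \eqref{eq:P} gives $\sum Q_i(y)\geq\lambda(K\langle\bar Y,Y\rangle-C|Y|^2)$. We have $|Y-\chi(|Y|)Y|\leq|Y|^2$ and $\inf\cE_v\leq\cE_v(p)=0$. Hence \eqref{eq:fixed} implies
$$E+\lambda K|\bar Y|^2\leq\lambda C_1\fint|Y|^2.$$
Choose $K=C_1$. For small $\varepsilon$ and $\theta$, \eqref{eq:var} now gives $E\leq E/2$, which proves the claim.

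Thus $u\equiv p$ and $v=v^0$. Then \eqref{eq:fixed} reads $0\leq\inf\cE_{v^0}$, contrary to \eqref{eq:neg}.
\end{proof}

\begin{lem}\label{lem:sec}
If \eqref{eq:U} holds, then $\sec_M\leq0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:nofocal}, Busemann functions are convex and Lemma \ref{lem:convex} applies. So $Q_i=P_{v_i}$ in Proposition \ref{prop:fixed}. Comparing \eqref{eq:slice} with \eqref{eq:fixed} gives $\bA(u)=0$. The trace $y$ is therefore constant, and it minimizes $\cE_{\Theta(y)}$.

Suppose that orthonormal vectors $V_1,X\in T_{p_1}\tM$ span a plane of positive curvature. Let $p_2=\exp_{p_1}\varepsilon X$, and let $V_2$ be the parallel translate of $V_1$ to $p_2$. Put $y^*=(p_1,p_2)$ and $y(t)=(\exp_{p_1}tV_1,\exp_{p_2}tV_2)$. Fix $\varepsilon>0$ small. The second variation formula gives $c>0$ with
$$\tfrac12d(y_1(t),y_2(t))^2\leq\tfrac12\varepsilon^2-ct^2+o(t^2).$$

Take $k=2$, $\kappa_1=1$, $\kappa_2=1/c$, $j(1)=1$ and $j(2)=j(3)=2$. Let $p=\exp_{p_1}(-BV_1)$ with $B$ large. Then $\nabla S(y^*)=(BV_1+F_1,F_2)$, where $F_l\perp V_l$ and $|F_l|=\varepsilon/c$. Put
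$$\eta_1^0=BV_1+F_1,\qquad\eta_2^0=BV_2+F_2,\qquad\eta_3^0=-BV_2.$$
The function $\cE^0=S+\sum P_{\eta_i^0}(y_{j(i)})$ has a critical point at $y^*$. By \eqref{eq:upper},
$$\cE^0(y(t))-\cE^0(y^*)\leq\tfrac12t^2\Big(1-2+\frac{2\Lambda\varepsilon^2}{c^2B}\Big)+o(t^2).$$
Fix $B$ so large that the bracket is negative. Then $y^*$ does not minimize $\cE^0$.

For $y:S^{n-1}\to\tM^2$, let $Y=\exp_{y^*}^{-1}y$ and $(\bar Y_1,\bar Y_2)=\fint Y/(1+|Y|)$. Define
$$\eta=(\eta_1^0-K\bar Y_1,\ \eta_2^0-K\bar Y_2,\ \eta_3^0),\qquad\Theta_i(y)=-\nabla P_{\eta_i}(p).$$
By Lemma \ref{lem:convex}, $\Theta$ is bounded and continuous, and $\cE_{\Theta(y)}$ equals $S+\sum P_{\eta_i}$ up to a constant.

Let $y$ be the constant trace obtained above for this $\Theta$, and let $v=\Theta(y)$. Convexity gives $P_{\eta_i}(y_{j(i)})\geq-\langle\eta_i,Y_{j(i)}\rangle$. Hence
$$0\geq\cE_v(y)-\cE_v(y^*)\geq S(y)-S(y^*)-\langle\nabla S(y^*),Y\rangle+\frac{K|Y|^2}{1+|Y|}\geq\frac{(K-C)|Y|^2}{1+|Y|}.$$
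The last step uses only that $S$ is smooth and non-negative, so $C$ is independent of $K$. For $K>C$ we get $y=y^*$ and $\eta=\eta^0$. Thus $y^*$ minimizes $\cE^0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
By Lemma \ref{lem:sec}, \eqref{eq:U} fails. Lemma \ref{lem:adm} turns the two expanders into stationary flows with the same initial map.

If $M$ has no focal points, every $d(q,\cdot)^2$ is convex on $\tM$. Its composition with the lift of a harmonic sphere is subharmonic, hence constant. As $q$ is arbitrary, the sphere is constant. The expanders are then smooth by \cite{SU}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:npc} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is immediate. Suppose that (1) fails. If $M$ has conjugate points, use Proposition \ref{prop:conj}; the smooth expander there also defines a stationary flow starting from $u_0$. Otherwise use Theorem \ref{thm:min}. In both cases (3) fails. The regularity statement follows from Lemma \ref{lem:adm} and \cite{SU}.
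\end{proof}

\section{Non-uniqueness of harmonic map flow on a closed domain}\label{sec:torus}
Let $\mathbb T^n=\R^n/(10\mathbb Z)^n$, and let $\Pi$ be the nearest point projection onto $M$. Put
$$\mathcal T(u)=\p_tu-\Delta u+D^2\Pi(u)(\nabla u,\nabla u).$$
For $M$-valued maps, $\mathcal T(u)=0$ is \eqref{eq:flow}. The following is a version, with polynomial weights, of the fixed point argument in \cite[Section 4]{Li}.

\begin{lem}\label{lem:correct}
For each $C_0$ there is $K_0$ with the following property. Let $K\geq K_0$, and let $\hat u:\mathbb T^n\times(0,T]\to M$ be smooth with $|\nabla\hat u|\leq C_0t^{-1/2}$ and $\mathcal T(\hat u)=O(t^K)$. Then for some $T'>0$ there is a smooth flow $u:\mathbb T^n\times(0,T']\to M$ with
$$|u-\hat u|+\sqrt t\,|\nabla(u-\hat u)|\leq t^K.$$
\end{lem}
\begin{proof}
Write $u=\hat u+w$, and work in the unit ball of the norm
$$\|w\|_K=\sup_{\mathbb T^n\times(0,T']}t^{-K}\big(|w|+\sqrt t|\nabla w|\big).$$
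For $w_1,w_2$ in this ball and small $T'$, the nonlinear terms differ by at most $C_1t^{K-1}\|w_1-w_2\|_K$, where $C_1=C_1(C_0,M)$. We have
$$\int_0^t\big(1+\sqrt t\,(t-\tau)^{-1/2}\big)\tau^{K-1}\dif\tau\leq CK^{-1/2}t^K.$$
So the Duhamel map has Lipschitz constant at most $\frac12$ for large $K$. The term $\mathcal T(\hat u)$ contributes $O(T')$ to the norm. For small $T'$ there is thus a fixed point, and it is smooth for $t>0$.

The equation gives $(\p_t-\Delta)|u-\Pi u|^2=-2|\nabla(u-\Pi u)|^2$. Since $u-\Pi u\to0$ uniformly as $t\to0$, the maximum principle shows that $u$ takes values in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
We first find a regular $0$-homogeneous map $u_0$ and constants $C_0$, $\sigma\geq0$ with the following property. For every $K$ there are smooth maps $u_1,u_2:\R^n\times(0,T]\to M$, for some $T>0$, such that
\begin{itemize}
\item $u_i(\cdot,t)\to u_0$ in $W^{1,2}_\loc$, and $|\nabla u_i|\leq C_0t^{-1/2}$;
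\item $\mathcal T(u_i)=O(t^K)$;
\item away from the origin, $u_i$ is smooth up to $t=0$ and $\mathcal T(u_i)$ vanishes to infinite order at $t=0$;
\item $\sup_{B_1}|u_1-u_2|\geq ct^\sigma$ for some $c>0$.
\end{itemize}

If $M$ has no conjugate points, then by hypothesis it has no non-constant harmonic $S^j$ with $2\leq j\leq n-1$. The two expanders of Theorem \ref{thm:min} are then smooth. By Lemma \ref{lem:adm}, their flows have these properties with $\sigma=0$.

If $M$ has conjugate points, let $u_1$ be the flow of the unstable expander $U=\gamma(a\varphi)$ from Proposition \ref{prop:conj}. We construct $u_2$ by a high order expansion, as in Grenier \cite{Gr}. Write $u_2=\exp_{U(\xi)}w(\xi,t)$ with $\xi=x/\sqrt t$, and express $w$ in a parallel frame along $\gamma$. The flow equation becomes
$$t\p_tw=\mathcal Jw+\mathcal Q(\xi,w,\nabla w).$$
Here $\mathcal J$ is $\cL$ plus a symmetric potential, and $\mathcal Q$ vanishes to second order in $(w,\nabla w)$. The potential and $\mathcal Q$ are smooth, with all derivatives bounded uniformly in $\xi$ for small $(w,\nabla w)$.

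Multiplication by $e^{|\xi|^2/8}$ conjugates $-\mathcal J$ to a harmonic oscillator plus a potential with bounded derivatives. So $\mathcal J$ has a largest eigenvalue $\sigma$ on $L^2(\mu)$, and $\sigma>0$ by instability. A corresponding eigenfunction $\psi_1$ lies in the space $\mathcal S$ of Schwartz functions multiplied by $e^{-|\xi|^2/8}$. For $l\geq2$, the operator $l\sigma-\mathcal J$ is invertible on $\mathcal S$.

We can therefore solve recursively for $\psi_l\in\mathcal S$ so that $\sum_{l\geq1}t^{l\sigma}\psi_l$ is a formal solution. A sufficiently long partial sum defines $u_2$. For small $T$ it has the listed properties, with $C_0=\sup|\nabla U|+1$.

In both cases $u_0=\exp_pG$ for a $0$-homogeneous map $G$ into $T_pM$ that is smooth off the origin. Take $\chi\in C_c^\infty(B_4\setminus\{0\})$ equal to $1$ near $\overline{B_2}\setminus B_1$. Let $\bar u$ be the smooth short time flow on $\mathbb T^n$ starting from $\exp_p(\chi G)$. On $\overline{B_2}\setminus B_1$, the equation determines the Taylor series of $u_i$ and $\bar u$ at $t=0$. So $u_i-\bar u$ vanishes to infinite order there.

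Choose $\vartheta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and put
$$\hat u_i=\Pi\big(\vartheta u_i+(1-\vartheta)\bar u\big).$$
These two maps have the same initial value, which is smooth away from the origin. For small $t$ they satisfy $|\nabla\hat u_i|\leq(C_0+1)t^{-1/2}$ and $\mathcal T(\hat u_i)=O(t^K)$.

Take $K>\sigma$ large enough for Lemma \ref{lem:correct}. The resulting flows converge in $W^{1,2}$ to the common initial value. Their distance in the supremum norm is at least $ct^\sigma-2t^K$, which is positive for small $t$.
\end{proof}

\begin{rmk}
Every closed surface satisfies the alternative in Theorem \ref{thm:torus}. Indeed, suppose that it has no conjugate points, and lift a harmonic sphere to $\tM$. In polar coordinates about a point outside the image, the metric is $\mathrm dr^2+J^2\mathrm d\theta^2$. The angle lifts to a real function on the sphere and solves $\operatorname{div}(J^2\nabla\theta)=0$, so it is constant. Then $r$ is harmonic, and it is constant as well.
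\end{rmk}

\end{document}
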